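\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
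\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Large abelian varieties of $\GL_2$-type as Jacobians]
{Abelian varieties of $\GL_2$-type of large dimension as Jacobians of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification.} Primary 11G10, 11G18,
14H40; Secondary 11F11, 11G20, 14H60.}

\keywords{Abelian varieties of $\GL_2$-type, Jacobians, Hecke correspondences,
modular curves, Shimura curves}

\begin{abstract}
We prove a converse to the Eichler--Shimura construction in large genus. Let
$C/\Q$ have good reduction outside $N$, and let its Jacobian be an isogeny
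factor of $J_0(N)$ without CM factors. If the genus exceeds a bound of size
$N^{o(1)}$, then $C$ is a congruence modular curve or a compact curve of
Shimura type. Under the Riemann hypothesis for symmetric squares, a power of
$\log N$ suffices. Both results follow from a criterion over number fields
which involves only two primes of good reduction and does not depend on the
level.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective geometrically irreducible curve of genus $g$
over a number field $k$, with Jacobian $J(C)$. An abelian variety $A/k$ is of
{\em real $\GL_2$-type} if $\Q\otimes\End_kA$ is a totally real field of
degree $\dim A$. By \cite{Ri} and \cite{KW}, over $\Q$ these are, up to
isogeny, the varieties $A_f$ attached to newforms $f\in S_2(\Gamma_0(N))$. It
is natural to ask which of them, and which of their products, are Jacobians.

In dimension two this happens often. Gonz\'alez, Gu\`ardia and Rotger
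\cite{GGR} determined the principal polarizations on such surfaces and the
curves which they define. These curves move in families, so the modularity of
$J(C)$ says little about $C$. In contrast, there are only finitely many new
modular curves of each genus $g\geq2$ \cite{BGGP}. In large genus the familiar
examples are modular curves and Shimura curves, whose Jacobians owe their
endomorphisms to Hecke correspondences.

Our purpose is to show that there are no other examples once the genus is
moderately large compared with the level. The statement needs some care,
because by Belyi's theorem every curve over $\bar\Q$ is uniformized by some
arithmetic Fuchsian group.

Let $B$ be a quaternion algebra over a totally real field $k_0$, split at
exactly one real place. Let $\cO$ be an order in $B$ and put
$PB^\times=B^\times/k_0^\times$. A superscript $1$ denotes elements of reduced
norm one, $\A_f$ the finite adeles of $k_0$, and $\cH$ the upper half plane.

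\begin{definition}\label{type}
A complex curve is of {\em Shimura type} if it is the compactification of
$\Gamma\backslash\cH$ for a Fuchsian group of finite covolume of the form
$$
\Gamma=\Lambda\cap U.
$$
Here $U$ is a compact subgroup of $PB^\times(\A_f)$, and
$\Lambda\subset PB^\times$ is commensurable with the image of $\cO[1/S]^1$, for
a nonempty finite set $S$ of primes at which $B$ splits.
\end{definition}

If $\Gamma$ has cusps, then $B=\mathrm M_2(\Q)$. By Serre's theorem \cite{Se},
every subgroup of finite index of $\SL_2(\Z[1/S])$ is a congruence subgroup.
Hence $\Gamma$ contains a principal congruence subgroup of $\PSL_2(\Z)$, and the
curve is a modular curve in the usual sense. If $\Gamma$ is cocompact, it is a
congruence group provided that $\cO[1/S]^1$ has the congruence subgroup
property. This is conjectured by Serre (see \cite{Rap}), and we do not prove
it.

Our main result is the following, where $\tau(N)$ is the number of divisors
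of $N$.

\begin{theorem}\label{main}
There is an absolute constant $c$ with the following property. Let $N\geq3$,
and let $C/\Q$ be a curve of genus $g$ with good reduction outside $N$ whose
Jacobian is isogenous over $\Q$ to an abelian subvariety of $J_0(N)$. Assume
that either
\begin{enumerate}
\item no newform occurring in $J(C)$ has complex multiplication (as is the case
when $N$ is squarefree), and
$$
g\geq\tau(N)^3\exp\bigl(c\sqrt{\log N\log\log N}\bigr);
$$
\item or the Riemann hypothesis holds for $L(s,\Sym^2f)$ for every newform $f$
occurring in $J(C)$, and $g\geq(\log N)^c$.
\end{enumerate}
Then $C_\C$ is of Shimura type.
\end{theorem}

The bound in (1) is $N^{o(1)}$, whereas $\dim J_0(N)=N^{1+o(1)}$. So the
theorem reaches very small factors of $J_0(N)$. It is deduced from a criterion
in which the level does not appear.

\begin{theorem}\label{criterion}
There is an absolute constant $c_0$ with the following property. Let $C$ be a
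curve of genus $g$ over a number field $k\subset\C$ whose Jacobian is isogenous
over $k$ to a product of abelian varieties of real $\GL_2$-type. Let $p$ and
$q>2p$ be odd primes such that $q+1$ is not a power of $2$. Suppose that $C$
has good reduction at two places of $k$ with completions $\Q_p$ and $\Q_q$, and
that
$$
\#C(\F_{p^2})\geq\tfrac34\,pg,\qquad
\#C(\F_{q^2})\geq\tfrac34\,qg,\qquad g\geq q^{c_0}.
$$
Then $C_\C$ is of Shimura type.
\end{theorem}

The condition at $\ell=p,q$ holds whenever the mean of the squares of the $g$
Hecke eigenvalues $a_\ell$ is at most $\frac54\ell$. The Sato--Tate law
predicts the mean $\ell$.

In section \ref{corr} we relate the multiplication of sections of general line
bundles to the difference varieties of $C$. In section \ref{many} we use this
to show that, on a curve with many points modulo $q$, a small endomorphism of
the Jacobian is induced by a difference of correspondences of small degree. In
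section \ref{gl2} we apply that result to the Hecke operators $T_p$ and $T_q$.
The second has a single branch lifting Frobenius, and this branch commutes with
the first. It follows that it defines an \'etale correspondence on a Galois
cover of an open part of $C$, which leads to Theorem \ref{criterion}. In the
last section we find suitable primes $p$, $q$ and obtain Theorem \ref{main}.

The closest earlier work is that of Ihara \cite{Ih}. He studied curves equipped
with a correspondence lifting the Eichler--Shimura congruence, their many points
over $\F_{q^2}$, and their relation with Shimura curves. Mochizuki \cite{Mo}
deduced from Margulis' theorem that an \'etale correspondence with unbounded
orbits forces arithmeticity; see also \cite{Kr} and \cite{Be}. In these works
the correspondence is given, while here it must be built from the Jacobian and
then shown to be \'etale. The idea that commuting maps preserve an orbifold
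structure goes back to Ritt \cite{Rit}. We also adapt arguments of Ogg
\cite{Og}, Langton \cite{La} and Drinfeld and Vl\u adu\c t \cite{DV}, as
indicated below.

\section{Endomorphisms and correspondences}\label{corr}

In this section $C$ is a curve of genus $g\geq2$ over an algebraically closed
field, $J=J(C)$, and $\gon C$ is the least degree of a nonconstant function on
$C$. We write $W_n-W_n\subset J$ for the closed set of classes of differences
of two effective divisors of degree $n$.

\subsection{Correspondences on a curve}

A {\em correspondence} is a divisor $Z$ on $C\times C$ none of whose components
is a fibre of a projection. Let $Z(x)$ be its restriction to $\{x\}\times C$,
let $Z^t$ be its transpose, and put $a(Z)=\deg Z(x)$ and $b(Z)=a(Z^t)$. It
induces the endomorphism $T_Z:x-x'\mapsto Z(x)-Z(x')$ of $J$. The classical
trace formula reads
$$
\langle Z,Z'\rangle:=a(Z)b(Z')+a(Z')b(Z)-Z\cdot Z'=\Tr(T_ZT_{Z'}^\dagger),
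$$
where $\dagger$ is the Rosati involution and the trace is taken on a Tate
module. This pairing is positive semidefinite on real divisors, and fibres lie
in its kernel.

Write $Z=Z^+-Z^-$, with $Z^\pm$ effective and without common components. We say
that $Z$ has {\em size at most $n$} if $a(Z^\pm)\leq n$.

\begin{lemma}\label{unique}
Let $4n<\gon C$.
\begin{itemize}
\item[(i)] A correspondence of size at most $n$ is determined by the
endomorphism which it induces.
\item[(ii)] In characteristic zero, if $T\in\End J$ satisfies
$T(x-x')\in W_n-W_n$ for all $x,x'\in C$, then $T$ is induced by a
correspondence of size at most $n$.
\end{itemize}
\end{lemma}

{\em Proof. } Let $R$ be the difference of two such correspondences inducing
the same endomorphism. The divisor $R(x)-R(x')$ is principal and its positive
part has degree at most $4n$, so it is zero. Thus $R$ is a sum of fibres, and
$R=0$.

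For (ii), fix $x_0\in C$ and let $\eta$ be a geometric generic point. The class
$T(\eta-x_0)$ is represented by a difference of effective divisors of degree
$n$. This difference is unique because $2n<\gon C$, so it is defined over the
function field of $C$. Take its closure in $C\times C$ and discard the fibres.
$\Box$

\subsection{Products of sections of general line bundles}

The next lemma is a weak form of Raynaud's condition \cite{Ra2} which holds for
every bundle.

\begin{lemma}\label{generic}
Let $\cM$ be a vector bundle of rank $m$ on $C$ such that
$H^0(\cM\otimes P)\neq0$ for general $P\in\Pic^d(C)$. Then $\cM$ has a nonzero
subbundle $\cN$ with
$$
\deg\cN\geq(g-1-d-m)\rk\cN .
$$
\end{lemma}

{\em Proof. } For a line bundle $P$, let $\cN(P)\subset\cM$ be the subbundle
such that $\cN(P)\otimes P$ is generically spanned by $H^0(\cM\otimes P)$. Then
$\cN(P)\subset\cN(P(y))$ for all $y\in C$. If $m_j$ is the rank of $\cN(P)$ for
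general $P$ of degree $d+j$, we have $1\leq m_0\leq m_1\leq\dots\leq m$. Hence
$m_{j-1}=m_j$ for some $1\leq j\leq m$.

For general $P$ of degree $d+j$ and general $y,y'\in C$, it follows that
$$
\cN(P)=\cN(P(-y))=\cN(P(y'-y)).
$$
A sum of $g$ general differences $y'-y$ is a general point of $J$. Therefore
$\cN(P)$ equals a fixed subbundle $\cN$ for general $P\in\Pic^{d+j}(C)$.

Near such a $P$ the dimension $h^0(\cN\otimes P)$ is constant, so every section
extends to all first order deformations of $P$. This means that the cup product
$H^1(\cO_C)\otimes H^0(\cN\otimes P)\to H^1(\cN\otimes P)$ is zero. By Serre
duality, so is the pairing
$$
H^0(\cN\otimes P)\otimes H^0(\Omega^1_C\otimes\cN^\vee\otimes P^{-1})
\longrightarrow H^0(\Omega^1_C).
$$
The first factor spans $\cN\otimes P$ generically, so the second vanishes. Thus
$H^1(\cN\otimes P)=0$, and $\chi(\cN\otimes P)\geq0$ gives the inequality.
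$\Box$

\begin{proposition}\label{products}
Let $r\geq1$ and $n=6r^2<\gon C$. Let $L_1,L_2$ be line bundles of degree zero
with $L_1\otimes L_2^{-1}\notin W_n-W_n$. Then, for general $P,P'$ of degree
$g-1+r$, the multiplication map
$$
\bigoplus_{i=1,2}H^0(P\otimes L_i)\otimes H^0(P'\otimes L_i^{-1})
\longrightarrow H^0(P\otimes P')
$$
is injective.
\end{proposition}

{\em Proof. } Fix $P$ such that the spaces $V_i=H^0(P\otimes L_i)$ have
dimension $r$, and let
$$
\cM=\ker\bigl((V_1\otimes L_1^{-1})\oplus(V_2\otimes L_2^{-1})\to P\bigr).
$$
This is a subbundle of rank $2r-1$, and the kernel of the multiplication map is
$H^0(\cM\otimes P')$. Suppose that it is nonzero for general $P'$. Lemma
\ref{generic} gives a nonzero subbundle $\cN\subset\cM$ with
$\deg\cN\geq-3r\rk\cN\geq-n$.

Every subsheaf of a trivial bundle has degree at most zero. If its degree is at
least $-n$, its saturation is a constant subbundle, because a nonconstant map
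from $C$ to a Grassmannian has degree at least $\gon C$.

Hence both the image and the kernel of $\cN\to V_1\otimes L_1^{-1}$ have degree
at least $-n$. The saturation of the kernel is then $V'\otimes L_2^{-1}$ for a
subspace $V'\subset V_2$. It lies in $\cM$, which forces $V'=0$. By symmetry,
$\cN$ injects into both summands.

Thus there are subspaces $V_i'\subset V_i$ such that $\cN$ is a subsheaf of
colength at most $n$ in $V_i'\otimes L_i^{-1}$, for $i=1,2$. For a suitable
effective divisor $D$ of degree $n$ we obtain injections
$$
V_1'\otimes L_1^{-1}(-D)\longrightarrow\cN\longrightarrow V_2'\otimes L_2^{-1}.
$$
So $L_1\otimes L_2^{-1}(D)$ has a nonzero section, against our assumption.
$\Box$

\section{Curves with many points}\label{many}

Throughout this section $q$ is an odd prime and $C$ is a curve of genus $g$
over $\Q_q$ with good reduction. We assume
$$
\nu:=\#C(\F_{q^2})\geq\tfrac34\,qg,\qquad g\geq q^{c_0}.
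$$
Let $K$ be the completion of the maximal unramified extension of $\Q_q$, with
residue field $\F=\bar\F_q$. Let $\mathcal C/\cO_K$ be the smooth model of $C$,
let $C_0/\F$ be its special fibre, and let $F:C_0\to C_0$ be the Frobenius
morphism, of degree $q$.

As in \cite{Og}, a function $t$ of degree $d\geq1$ on $C_0$ agrees with
$t\circ F^2$ on at most $(q^2+1)d$ points. Since the gonality does not increase
under specialization,
\begin{equation}\label{gonality}
\gon C_{\bar K}\geq\gon C_0\geq\frac{\nu}{q^2+1}\geq\frac g{2q}.
\end{equation}

Put
$$
r=\lceil10q^2\log g\rceil,\qquad n=6r^2,\qquad\kappa=\lceil\log_qn\rceil\geq2 .
$$
We have $\kappa^2\log q\ll\log q+(\log\log g)^2$. We may therefore fix the
absolute constant $c_0$ so large that
\begin{equation}\label{sizes}
\kappa\leq\log g,\qquad4n^2<\frac g{2q},\qquad
n\,q^{1200\kappa^2}\leq\frac g{100}.
\end{equation}

\subsection{Maps to Grassmannians}

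We first extend (\ref{gonality}) to higher rank.

\begin{proposition}\label{grass}
Let $\cU$ be a subbundle of rank $\rho\geq1$ and degree at least $-\delta$ of
the trivial bundle $\cO^{2\rho}$ on $C_K$. Assume that $\cU_x\cap\cU_y=0$ for
general $x,y$. If $j\geq1$ is an integer with $q^{2j}>\delta$, then
$$
\rho\,\nu\leq2j(q^2+1)\,\delta .
$$
\end{proposition}

{\em Proof. } We begin by choosing a good integral structure, following
\cite{La}. Let $O_1$ and $O_2$ be the local rings of $\mathcal C$ and of
$\mathcal C\times\mathcal C$ at the generic points of their special fibres.
Both are discrete valuation rings with uniformizer $q$. For a lattice
$H\subset K^{2\rho}$, let $U_H$ be the intersection of $H\otimes O_1$ with the
generic fibre of $\cU$, and put
$$
\mu(H)=\operatorname{length}\bigl((H\otimes O_2)/(p_1^*U_H+p_2^*U_H)\bigr).
$$
This is finite by hypothesis. Choose $H$ with $\mu(H)$ minimal. The reduction
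of $U_H$ defines a subbundle $\bar\cU$ of $(H/qH)\otimes\cO_{C_0}$. Its degree
is at least $-\delta$, since the Pl\"ucker coordinates can only acquire common
zeros.

Let $V\subset H/qH$ have dimension $\rho$, let $H'\subset H$ be its preimage,
and let $i=\dim(V\cap\bar\cU_x)$ for general $x$. Then $H/H'$ has length $\rho$
and $U_H/U_{H'}$ has length $\rho-i$. Hence $\mu(H')=\mu(H)+\rho-2i$, and
minimality gives $i\leq\rho/2$. Taking $V=\bar\cU_y$, we see that the function
$$
d(x,y)=\rho-\dim(\bar\cU_x\cap\bar\cU_y)
$$
has generic value $s_0\geq\rho/2$ on $C_0\times C_0$.

For $\theta\in\End(H/qH)$, let $\Delta_\theta(x,y)$ be the determinant of
$$
\bar\cU_x\oplus\bar\cU_y\longrightarrow H/qH,\qquad(v,w)\mapsto v+w+\theta w .
$$
It is a section of a line bundle of degree at most $\delta$ in each variable.
For $0\leq s\leq\rho$, we have $d(x,y)\geq s$ if and only if
$\Delta_\theta(x,y)\neq0$ for some $\theta$ of rank at most $\rho-s$.

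Choose $\theta$ of rank at most $\rho-s_0$ with $\Delta_\theta\neq0$. The graph
of $F^{2j}$ has degree $q^{2j}>\delta$ over the second factor, so it is not
contained in the divisor of $\Delta_\theta$. Thus $d(x,F^{2j}x)\geq\rho/2$ for
general $x$. Since $d$ satisfies the triangle inequality, the generic value $s$
of $d(x,F^2x)$ is at least $\rho/(2j)$.

Now choose $\theta$ of rank at most $\rho-s$ such that $\Delta_\theta(x,F^2x)$
is not identically zero. This section has at most $(q^2+1)\delta$ zeros. At
each of the $\nu$ fixed points of $F^2$ the matrix has corank at least $s$, so
its determinant vanishes to order at least $s$. Therefore
$s\nu\leq(q^2+1)\delta$. $\Box$

\subsection{Effective correspondences in characteristic $q$}

An irreducible correspondence $X$ on $C_0$ is separable over at least one of
the two factors. We may thus write
$$
a(X)=a_s\,q^{\max(0,-h)},\qquad b(X)=b_s\,q^{\max(0,h)},
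$$
where $a_s$, $b_s$ are the separable degrees and $h=h(X)\in\Z$. We call $X$
{\em separable} if $h(X)=0$. The graph $\Pi$ of $F$ has $h(\Pi)=1$, and
$h(\Pi^t)=-1$.

The homeomorphism $1\times F^2$ permutes the irreducible correspondences. It
preserves $a_s$ and $b_s$ and increases $h$ by $2$. We call its orbits
$(X_i)_{i\in\Z}$ {\em chains}. For instance, $\Pi^t$ and $\Pi$ are consecutive
members of a chain.

Put $e_X=X/\sqrt{a(X)b(X)}$. Given an effective correspondence
$Z=\sum z_Xe_X$, write $z_i=z_{X_i}$ along each chain and define
$$
\cD(Z)=\sum_{\text{chains}}\frac1{a_s}\sum_i(z_i-z_{i+1})^2,\qquad
\cS(Z)=\sum_{\text{chains}}\frac1{a_s}\sum_iz_i^2 .
$$
If $X$ has multiplicity $m_X$ in $Z$, then
\begin{equation}\label{coefficient}
z_X^2=m_X^2\,a_sb_s\,q^{|h(X)|}.
\end{equation}

\begin{lemma}\label{energy}
Let $Z$ be an effective correspondence on $C_0$.
\begin{itemize}
\item[(i)] If $a(Z)\leq n$, then $b(Z)\leq\cS(Z)\leq6\kappa^2\cD(Z)$.
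\item[(ii)] If $Z=Z^t$ has an inseparable component, then $\cD(Z)\geq2q$.
\item[(iii)] If all components of $Z$ are separable, then $\cD(Z)\geq2b(Z)$ and
$\cD(\Pi+\Pi^t+Z)=2q+\cD(Z)$.
\end{itemize}
\end{lemma}

{\em Proof. } The inequality $b(Z)\leq\cS(Z)$ follows from
(\ref{coefficient}). Fix a chain which meets $Z$. Let $M=\max z_i$, and let
$h_0$ be the largest value of $|h(X_i)|$ with $z_i\neq0$. For each $t\geq0$
there are at most two indices with $|h(X_i)|=h_0-2t$. For these we have
$z_i\leq q^{\kappa-t}M$, because all multiplicities are at most
$n\leq q^\kappa$. Hence $\sum z_i^2\leq(2\kappa+3)M^2$. Moreover, the maximum
is attained with $t\leq\kappa$, that is, within $\kappa+1$ steps of an index
where $z_i=0$. By Cauchy--Schwarz, $M^2\leq(\kappa+1)\sum(z_i-z_{i+1})^2$. This
yields (i).

In (ii), there is a chain whose last component in $Z$ has $h>0$, and a chain
whose first component in $Z$ has $h<0$. The step after the former and the step
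before the latter each contribute at least $q$ to $\cD(Z)$.

For (iii), a chain has at most one separable member, and the chain of $\Pi$ has
none. $\Box$

The next inequality is a version for correspondences of the positivity argument
of \cite{DV}.

\begin{proposition}\label{positive}
If $Z$ is an effective correspondence on $C_0$ with $a(Z)\leq n$, then
$\langle Z,Z\rangle\geq0.73\,g\,\cD(Z)$.
\end{proposition}

{\em Proof. } The operator $u=q^{-1}(1\times F^2)_*$ preserves intersection
numbers, divides $a$ by $q$ and multiplies $b$ by $q$. In particular
$ue_{X_i}=e_{X_{i+1}}$. We claim that
\begin{equation}\label{meet}
e_{X_i}\cdot e_{X_{i+1}}\geq\frac{\nu}{q\,a_s}.
\end{equation}
The left side does not depend on $i$, so we may assume that $X=X_i$ has
$a(X)=a_s$. The number $X\cdot(1\times F^2)_*X$ is the degree of the pullback
of $X$ by the map $(x,F^2y)$ on the normalization of $X$. Consider a point of
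the normalization at which $y$ is fixed by $F^2$, and a local equation
$\vartheta$ of $X$. There
$\vartheta(x,F^2y)=\vartheta(x,F^2y)-\vartheta(x,y)$ vanishes to order at least
the ramification index of $y$. Hence $X\cdot(1\times F^2)_*X\geq\nu\,b(X)$,
which is (\ref{meet}).

Let $t=1200\kappa^2$, and define a real divisor $Y=\sum y_Xe_X$ by
$$
y_i=(z_i^2+z_{i-1}^2+\dots+z_{i-t+1}^2)^{1/2}
$$
along each chain. Write $u^lZ=\sum z^{(l)}_Xe_X$ and
$$
c_{X,X'}=y_Xy_{X'}-\sum_{l=0}^{t-1}z_X^{(l)}z_{X'}^{(l)}.
$$
Then $c_{X,X}=0$, and $0\leq c_{X,X'}\leq y_Xy_{X'}$ by Cauchy--Schwarz.
Distinct irreducible curves intersect nonnegatively, so
\begin{align*}
\langle Y,Y\rangle-t\langle Z,Z\rangle
&=\sum_{X,X'}c_{X,X'}\langle e_X,e_{X'}\rangle\\
&\leq2a(Y)b(Y)-\frac\nu q\sum_{\text{chains}}\frac2{a_s}\sum_ic_{X_i,X_{i+1}}.
\end{align*}
On each chain $\sum y_i^2=t\sum z_i^2$, and therefore
$$
2\sum_ic_{X_i,X_{i+1}}=t\sum_i(z_i-z_{i+1})^2-\sum_i(y_i-y_{i+1})^2 .
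$$
The last sum is at most $\sum|y_i^2-y_{i+1}^2|\leq2\sum z_i^2$. Also
$Y\leq\sum_{l<t}u^lZ$, whence $a(Y)\leq2n$ and $b(Y)\leq q^tb(Z)$. Since
$\langle Y,Y\rangle\geq0$, we obtain
$$
\langle Z,Z\rangle\geq\frac\nu q\Bigl(\cD(Z)-\frac2t\cS(Z)\Bigr)
-\frac{4nq^t}t\,b(Z).
$$
By Lemma \ref{energy}(i) and (\ref{sizes}), the right side is at least
$(\frac34\cdot\frac{99}{100}-\frac1{100})\,g\,\cD(Z)$. $\Box$

\subsection{Small endomorphisms}

\begin{theorem}\label{small}
Let $T\in\End_KJ(C)$ satisfy $T^\dagger=T$ and $\Tr(T^2)\leq3qg$. Then $T$ is
induced by a unique correspondence $R$ of size at most $n$. It is symmetric,
the reductions $\bar R^\pm$ of $R^\pm$ contain no fibres, and
$$
0.72\,g\,\bigl(\cD(\bar R^+)+\cD(\bar R^-)\bigr)\leq\Tr(T^2).
$$
\end{theorem}

{\em Proof. } Let $\cL$ be a line bundle on $(C\times C)_K$ which induces $T$
and has degree zero on the fibres of both projections. Its self-intersection is
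$-\Tr(T^2)$.

Take general $P,P'$ of degree $g-1+r$. They may be chosen over $K$, because
$K$-points are Zariski dense in $\Pic^{g-1+r}(C)$. The special line bundles of
this degree form a set of codimension $r+1\geq2$, so $P\otimes\cL_x$ and
$P'\otimes\cL_x^{-1}$ are nonspecial for every $x$. Hence
$$
\cE=p_{1*}(\cL\otimes p_2^*P),\qquad\cE'=p_{1*}(\cL^{-1}\otimes p_2^*P')
$$
are vector bundles of rank $r$. By Grothendieck--Riemann--Roch, each has degree
$-\Tr(T^2)/2$. Multiplication of sections gives a map
$$
\cE\otimes\cE'\longrightarrow H^0(P\otimes P')\otimes\cO_C .
$$

Suppose that $T(x_1-x_2)\notin W_n-W_n$ for some $x_1,x_2$. By Proposition
\ref{products}, the direct sum of the fibres of $\cE\otimes\cE'$ at $x_1$ and
$x_2$ injects into $H^0(P\otimes P')$. Compose with a general projection to
$K^{2r^2}$ and saturate the image. We obtain a subbundle as in Proposition
\ref{grass}, with $\rho=r^2$ and $\delta=3qgr\leq g^2$. We may take
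$j\leq\log g$, and the proposition gives $r\leq8(q^2+1)\log g$. This
contradicts the choice of $r$. By Lemma \ref{unique}, $R$ exists and is unique.
In particular it is defined over $K$.

Let $\mathcal R$ be the closure of $R^+$ or $R^-$ in
$\mathcal C\times\mathcal C$. On each fibre of the first projection,
$\cO(\mathcal R)$ has degree less than the gonality. By semicontinuity, its
space of sections there has dimension exactly one. So $p_{1*}\cO(\mathcal R)$
is a line bundle on $\mathcal C$, compatible with base change. Its canonical
section vanishes precisely at the points $x$ whose fibre lies in $\mathcal R$.
This locus is a divisor with no horizontal and no vertical component, so it is
empty.

Consequently $\bar R^\pm$ is the sum of a correspondence $Z_\pm$ and possibly
some fibres $C_0\times\{y\}$. In particular $b(R^\pm)=b(Z_\pm)$ and
$\langle R^\pm,R^\pm\rangle=\langle Z_\pm,Z_\pm\rangle$. Put
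$D=\cD(Z_+)+\cD(Z_-)$. As $R^+\cdot R^-\geq0$, we have
$$
\langle R^+,R^-\rangle\leq n\bigl(b(R^+)+b(R^-)\bigr)\leq6\kappa^2nD .
$$
Proposition \ref{positive} and (\ref{sizes}) now give
$$
\Tr(T^2)=\langle R,R\rangle\geq0.73\,gD-12\kappa^2nD\geq0.72\,gD .
$$
Thus $D<5q$ and $b(R^\pm)\leq30\kappa^2q\leq n$. So $R^t$ also has size at most
$n$. Since it induces $T^\dagger=T$, it equals $R$. By symmetry $\bar R^\pm$
contains no fibres at all, and $\bar R^\pm=Z_\pm$. $\Box$

\section{Jacobians of real $\GL_2$-type}\label{gl2}

We now prove Theorem \ref{criterion}. We keep its hypotheses, together with the
notation of section \ref{many} at the given place above $q$. We identify
$\bar K$ with $\C$ by an isomorphism of fields over $k$.

\subsection{Hecke correspondences}

\begin{lemma}\label{hecke}
For $\ell=p,q$ there is a central element $T_\ell=T_\ell^\dagger$ of
$\End_kJ(C)$ whose reduction at the given place above $\ell$ is the sum of
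Frobenius and Verschiebung. It satisfies $\Tr(T_\ell^2)\leq2.51\,\ell g$.
\end{lemma}

{\em Proof. } Let $A$ be a factor of real $\GL_2$-type, with field $E$, and let
$\ell'\neq\ell$ be a prime. The rational Tate module of $A$ is free of rank two
over $E\otimes\Q_{\ell'}$, and Frobenius has determinant $\ell$ on it by the
Weil pairing. So the sum of Frobenius and Verschiebung acts as an element of
$E\otimes\Q_{\ell'}$. Being an endomorphism of the reduction, it lies in $E$.
This defines $T_\ell\in\Q\otimes\End_kJ(C)$. It is central and symmetric
because reduction of endomorphisms is injective.

Choose $m\geq1$ such that $mT_\ell$ is an endomorphism. It kills the special
fibre of the finite flat group scheme $J(C)[m]$ over $\Z_\ell$. Since $\ell$ is
odd, kernels of morphisms of such group schemes are flat
\cite[Cor.~3.3.6]{Ra1}. Hence $mT_\ell$ kills $J(C)[m]$, and $T_\ell$ is an
endomorphism. Finally,
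$$
\Tr(T_\ell^2)=4\ell g+2(\ell^2+1)-2\,\#C(\F_{\ell^2})\leq2.51\,\ell g.
\quad\Box
$$

Let $R_p$ and $R_q$ be the correspondences attached to $T_p$ and $T_q$ by
Theorem \ref{small}. By uniqueness they are defined over $k$. Let $G$ be the
reduced divisor underlying $R_p^+$. It is symmetric, so it defines a graph on
the points of $C$ over any algebraically closed field containing $k$. We call
the connected components of this graph {\em $G$-orbits}.

\begin{proposition}\label{pair}
The following hold.
\begin{itemize}
\item[(i)] $\bar R_q^+=\Pi+\Pi^t+\bar R_q^-$. All components of $\bar R_q^-$
are separable, and $a(R_q^-)=b(R_q^-)<q/2$.
\item[(ii)] All components of the reduction of $G$ modulo $q$ are separable.
\item[(iii)] $G\circ R_q=R_q\circ G$.
\item[(iv)] The $G$-orbit of a generic point is infinite.
\end{itemize}
\end{proposition}

{\em Proof. } The equality in (i) follows from Lemma \ref{unique}(i) on $C_0$.
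By Theorem \ref{small}, the reductions modulo $q$ satisfy
$$
\cD(\bar R_\ell^+)+\cD(\bar R_\ell^-)\leq3.5\,\ell\qquad(\ell=p,q).
$$
If $\bar R_q^-$ had an inseparable component, the left side for $\ell=q$ would
be at least $4q$ by Lemma \ref{energy}(ii). So it has none, and Lemma
\ref{energy}(iii) gives $2q+4b(R_q^-)\leq3.5q$. This proves (i). Part (ii)
follows from Lemma \ref{energy}(ii) and $3.5p<2q$.

Both sides of (iii) have size at most $n^2$. They induce the same endomorphism,
because $T_q$ is central and $G$ is defined over $k$. Hence they agree by Lemma
\ref{unique}(i) and (\ref{sizes}).

As in (\ref{gonality}), the reduction of $C$ modulo $p$ has gonality at least
$g/(2p)$. By Lemma \ref{unique}(i), the reduction of $R_p$ modulo $p$ is, up to
fibres, the sum of the graph of Frobenius and its transpose. So the reduction
of the $m$-th iterate of $G$ contains the graph of the $m$-th power of
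Frobenius. The iterates are therefore not supported on a fixed curve, which
proves (iv). $\Box$

The following is a special case of known finiteness statements for
correspondences (cf.\ \cite{Be}); we include a short proof.

\begin{lemma}\label{cusps}
The union $\Sigma_0$ of the finite $G$-orbits in $C(\C)$ is finite.
\end{lemma}

{\em Proof. } Let $\pi_1,\pi_2$ be the projections from the normalization of
$G$. If the lemma fails, there are three finite orbits $D_1,D_2,D_3$ containing
no branch point of $\pi_1$ or $\pi_2$. Then $\pi_1^*D_i=\pi_2^*D_i$. For
$i=1,2$, let $\omega_i$ be the unique differential with simple poles, residue
divisor $|D_3|D_i-|D_i|D_3$, and purely imaginary periods. The form
$\pi_1^*\omega_i-\pi_2^*\omega_i$ is holomorphic with purely imaginary periods,
so it vanishes. The nonconstant function $\omega_1/\omega_2$ is thus constant
on $G$-orbits, contrary to Proposition \ref{pair}(iv). $\Box$

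\subsection{The Frobenius branch}

Let $\Omega$ be an algebraic closure of $\bar K(C)$, and let $\xi\in C(\Omega)$
be the tautological point. Extend to $\Omega$ the valuation defined by the
special fibre. Its residue field is an algebraic closure of $\F(C_0)$. Let
$\cP\subset C(\Omega)$ be the set of points $x$ whose reduction $\bar x$ is not
defined over $\F$. All of them are generic over $\bar K$.

For $x\in\cP$, the separable closure of $\F(\bar x)$ is the $q^i$-th power of
the separable closure of $\F(\bar\xi)$ for a unique $i=i(x)\in\Z$. We call it
the {\em depth} of $x$. If $(\bar x,\bar y)$ lies on an irreducible
correspondence $X$, then $i(y)=i(x)+h(X)$.

By Proposition \ref{pair}, all points of $G(x)$ have depth $i(x)$. The divisor
$R_q(x)$ contains exactly one point of depth $i(x)+1$, with multiplicity one.
We denote it by $\varphi x$. Let $\Phi$ be the unique irreducible component of
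$R_q^+$ over $\bar K$ whose reduction contains $\Pi$. Then
$(x,\varphi x)\in\Phi$ for all $x\in\cP$.

\begin{lemma}\label{square}
For $x\in\cP$, the map $\varphi$ is a bijection from $G(x)$ to $G(\varphi x)$.
For $x'\in G(x)$, the point $\varphi x'$ is defined over $\bar K(x',\varphi x)$,
and $x'$ is defined over $\bar K(x,\varphi x')$.
\end{lemma}

{\em Proof. } Comparing the points of depth $i(x)+1$ in Proposition
\ref{pair}(iii) gives
$$
\sum_{x'\in G(x)}\varphi x'=G(\varphi x).
$$
The right side is reduced, whence the first claim. Considering depths, we see
that $\varphi x'$ is the only point of $\Phi(x')\cap G(\varphi x)$. Likewise, a
point $x''$ of $G(x)\cap\Phi^t(\varphi x')$ satisfies $\varphi x''=\varphi x'$,
and so equals $x'$. The remaining claims follow by Galois theory. $\Box$

\begin{proposition}\label{etale}
There are an arithmetic Fuchsian group $\Gamma$ and an element $\alpha$ of its
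commensurator such that $C(\C)\setminus\Sigma_0=\Gamma\backslash\cH$ and $\Phi$
is the closure of the image of $z\mapsto(z,\alpha z)$. The group
$\Lambda=\langle\Gamma,\alpha\rangle$ is not discrete.
\end{proposition}

{\em Proof. } Let $\Sigma$ be the set of branch points of the two projections
from the normalization of $\Phi$, and fix $m\geq|\Sigma|$. Let
$\cB\subset\cP$ be the ball of radius $m$ around $\xi$ in the graph defined by
$G$. By Lemma \ref{square}, $\varphi\cB$ is the ball of radius $m$ around
$\varphi\xi$. Put
$$
L=\bar K(\cB),\qquad L'=\bar K(\varphi\cB),\qquad M=LL'.
$$
The field $L$ is the function field of a Galois cover $Y\to C$. The isomorphism
$\bar K(\xi)\simeq\bar K(\varphi\xi)$ extends to an isomorphism $L\simeq L'$.
So $M$ is the function field of a curve with two maps to $Y$, lying above the
two projections of $\Phi$. Applying Lemma \ref{square} along paths in the
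connected graph $\cB$, we find
\begin{equation}\label{every}
M=L(\varphi x)=L'(x)\qquad\text{for every }x\in\cB .
\end{equation}

Let $w$ be a place of $M$ over $\bar K$. Extend it to $\Omega$, and write
$x_w\in C(\bar K)$ for the specialization of $x$. Suppose that $w$ ramifies
over $L$. By (\ref{every}), $x_w\in\Sigma$ for every $x\in\cB$. Since $G(x)$
specializes to $G(x_w)$, the ball of radius $m$ around $\xi_w$ lies in
$\Sigma$. As $m\geq|\Sigma|$, this ball is a whole $G$-orbit, and
$\xi_w\in\Sigma_0$. In the same way, if $w$ ramifies over $L'$ then
$(\varphi\xi)_w\in\Sigma_0$.

Next, $\varphi$ maps the $G$-orbit of $\xi$ onto that of $\varphi\xi$. After
specialization, every point in the orbit of $\xi_w$ is joined by $\Phi$ to a
point in the orbit of $(\varphi\xi)_w$, and conversely. Hence
$\xi_w\in\Sigma_0$ if and only if $(\varphi\xi)_w\in\Sigma_0$.

Let $Y^\circ$ be the complement in $Y$ of the preimage of the finite set
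$\Sigma_0$. We have shown that $M$ defines a curve with two finite \'etale maps
to $Y^\circ$. Identify the universal cover of $Y^\circ$ with $\cH$, and let
$\Gamma$ be the group of all lifts of elements of $\Gal(Y/C)$. The two maps
lift to the identity and to an element $\alpha\in\PSL_2(\R)$ which
commensurates $\Gamma$. This gives the descriptions of $C$ and $\Phi$.

The points $\xi,\varphi\xi,\varphi^2\xi,\dots$ have different depths, so the
generic orbits of $\Phi$ are infinite. Thus $[\Lambda:\Gamma]=\infty$, and
$\Lambda$ is not discrete. By Margulis' theorem \cite[Ch.~IX]{Ma}, a lattice in
$\PSL_2(\R)$ whose commensurator is not discrete is arithmetic. $\Box$

\subsection{The uniformizing group}

Let $B/k_0$ be the quaternion algebra of $\Gamma$. The commensurator of
$\Gamma$ lies in $PB^\times$ \cite[\S8.4]{MR}, and hence so does $\Lambda$. Let
$U$ be the closure of $\Gamma$ in $PB^\times(\A_f)$, which is compact. The
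elements of $U\cap PB^\times$ which preserve $\cH$ form a Fuchsian group
$\Gamma^c$, containing $\Gamma$ with finite index.

\begin{lemma}\label{degree}
The correspondence $\Phi$ is symmetric and reduces to $\Pi+\Pi^t$.
\end{lemma}

{\em Proof. } The degrees of $\Phi$ are
$[\Gamma:\Gamma\cap\alpha^{-1}\Gamma\alpha]$ and
$[\Gamma:\Gamma\cap\alpha\Gamma\alpha^{-1}]$. The two subgroups are conjugate
and so have the same covolume. Thus the degrees have a common value $d$. If the
reduction of $\Phi$ did not contain $\Pi^t$, Proposition \ref{pair}(i) would
give $a(\Phi)<1+q/2<q\leq b(\Phi)$. So it contains $\Pi^t$. It follows that
$\Phi^t=\Phi$ and $q+1\leq d<2q$. We must show that $d=q+1$.

Let $\mathfrak G$ be the Galois group of the $d$ points of $\Phi(\xi)$ over
$\bar K(\xi)$. Equivalently, it is the permutation group induced by $\Gamma$ on
the cosets of $\Gamma\cap\alpha^{-1}\Gamma\alpha$. Some point of $\Phi(\xi)$
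has depth $-1$, so its field of definition has inseparable residue extension.
Hence $q$ divides $|\mathfrak G|$. Since $d<2q$, the transitive group
$\mathfrak G$ contains a $q$-cycle and is primitive.

We claim that $\mathfrak G$ does not contain the alternating group
$\mathfrak A_d$. Let $\pi:C\to C^c$ be the map defined by
$\Gamma\subset\Gamma^c$. As $\bar K(C)$ is finite over $\bar K(C^c)$, there is
a function $t\in\bar K(C^c)$ whose reduction $\bar t\in\F(C_0)$ is nonconstant.
If $y,y'\in\cP$ and $\pi(y)=\pi(y')$, then $\bar t(\bar y)=\bar t(\bar y')$,
and so $y$ and $y'$ have the same depth. Thus no other point of $\Phi(\xi)$ has
the same image as $\varphi\xi$. By transitivity, $\pi$ is injective on
$\Phi(\xi)$. In terms of groups, this says that
$$
\Gamma\cap\alpha^{-1}\Gamma\alpha=\Gamma\cap\alpha^{-1}\Gamma^c\alpha
=\Gamma\cap\alpha^{-1}U\alpha .
$$
This subgroup of finite index is therefore closed in $\Gamma$ for the adelic
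topology, and $\mathfrak G$ is a continuous quotient of $U$.

A compact subgroup of $PB^\times(k_{0,v})$ is either prosolvable or an
extension of a subgroup of $\PGL_2$ of the residue field by a prosolvable
group. By Dickson's list of such subgroups, every nonabelian composition factor
of $\mathfrak G$ is $\PSL_2$ of a finite field. Since $d\geq8$, the claim
follows.

By \cite[Theorem 1.2]{Jo}, if a primitive group of degree $d$ not containing
$\mathfrak A_d$ contains a cycle with at least two fixed points, then the cycle
has exactly two and $d-1$ is a prime power. For our $q$-cycle this would make
$q+1$ a power of $2$, which is excluded. Hence $d=q+1$. $\Box$

\medskip

{\em Proof of Theorem \ref{criterion}. } Consider the graph defined by $\Phi$
on the $\Phi$-orbit of $\xi$. By Lemma \ref{degree}, adjacent vertices have
depths differing by one, and each vertex has exactly one neighbour of greater
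depth. A vertex of least depth in a cycle would have two such neighbours. So
the graph is a tree of valency $q+1$.

Replacing $\xi$ by the image of a very general point of $\cH$, we identify its
vertex set with $\Gamma\backslash\Lambda$. Thus $\Lambda$ acts on the tree, and
$\Gamma$ is the stabilizer of a vertex. It permutes the neighbours of that
vertex transitively, so it fixes no other point of the tree. The group
$\Lambda\cap U=\Lambda\cap\Gamma^c$ contains $\Gamma$ with finite index. It
therefore has a finite orbit and fixes a point, which must be that same vertex.
Hence
$$
\Gamma=\Lambda\cap U .
$$

It remains to show that $\Lambda$ is $S$-arithmetic, which is a standard
argument. Let $\Gamma^1\subset\Lambda^1$ be the preimages of $\Gamma$ and
$\Lambda$ in $B^1$. Their images have finite index in $\Gamma$ and $\Lambda$,
because these groups are finitely generated and $k_0^\times/k_0^{\times2}$ has
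exponent two. By strong approximation, the closure $U^1$ of $\Gamma^1$ in
$B^1(\A_f)$ is compact and open. The closure of $\Lambda^1$ is then the open
subgroup $H=U^1\Lambda^1$.

Let $S$ be the finite set of primes at which $\Lambda^1$ is unbounded. It is
nonempty because $\Lambda$ is not discrete, and $B$ splits at each $v\in S$. A
proper open subgroup of $\SL_2(k_{0,v})$ is compact \cite{Pr}, so $H$ projects
onto $\SL_2(k_{0,v})$ for $v\in S$. Then $H\cap\SL_2(k_{0,v})$ is open and
normal in $\SL_2(k_{0,v})$, and hence is the whole group. Consequently $H$ is
the product of the groups $\SL_2(k_{0,v})$, $v\in S$, with a compact open
subgroup away from $S$. So $H\cap B^1$ is commensurable with $\cO[1/S]^1$.
Finally, $H\cap B^1=(U^1\cap B^1)\Lambda^1$ contains $\Lambda^1$ with finite
index, because $\Gamma^1$ has finite index in $U^1\cap B^1$. $\Box$

\section{The modular case}\label{modular}

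Let $C$ and $N$ be as in Theorem \ref{main}. Write
$L(s,J(C))=\prod_{i=1}^gL(s,f_i)$, where the $f_i$ are newforms of trivial
character and level dividing $N$. Each newform occurs at most $\tau(N)$ times.
For a prime $\ell\nmid N$ put
$$
\lambda_f(\ell^2)=\frac{a_\ell(f)^2}{\ell}-1\in[-1,3].
$$
This is the $\ell$-th coefficient of $L(s,\Sym^2f)$, and
$$
\#C(\F_{\ell^2})=\ell^2+1+\ell\Bigl(g-\sum_{i=1}^g\lambda_{f_i}(\ell^2)\Bigr).
$$
So the point count required in Theorem \ref{criterion} holds as soon as
\begin{equation}\label{good}
\sum_{i=1}^g\lambda_{f_i}(\ell^2)\leq\frac g4 .
\end{equation}

We shall use three known facts.

\begin{itemize}
\item[(a)] The function $L(s,\Sym^2f)$ is entire and has conductor $N^{O(1)}$.
If $f$ has no complex multiplication, it is the $L$-function of a cuspidal
representation of $\GL_3$ \cite{GJ}.
\item[(b)] Two newforms of trivial character with the same symmetric square
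are quadratic twists of each other \cite[Theorem 4.1.2]{Ram}. Hence at most
$2\tau(N)$ newforms of level dividing $N$ share a symmetric square.
\item[(c)] For $Q,T\geq1$ and $0\leq\eta\leq1$, the $L$-functions of all
cuspidal representations of $\GL_3$ over $\Q$ with trivial central character
and analytic conductor at most $Q$ have altogether $O((QT)^{c_1\eta})$ zeros
with $\operatorname{Re}s>1-\eta$ and $|\operatorname{Im}s|\leq T$. Here $c_1$
is absolute \cite[Theorem 1.2]{TZ}.
\end{itemize}

{\em Proof of Theorem \ref{main}. } Since $g\leq\dim J_0(N)$, enlarging $c$
makes the hypotheses vacuous for bounded $N$. So we may assume that $N$ is
large. Put
$$
x=\tfrac1{10}\,g^{1/c_0},\qquad\eta=\frac{2\log\log N}{\log x}.
$$
For large $c$ we have $x\geq(\log N)^4$ in both cases, and hence
$\eta\leq1/2$. Call an index $i$ {\em exceptional} if $L(s,\Sym^2f_i)$ has a
zero with $\operatorname{Re}s>1-\eta$ and $|\operatorname{Im}s|\leq(\log N)^2$.

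In case (2) there are no exceptional indices. In case (1), facts (a), (b) and
(c) bound their number by
$$
O\Bigl(\tau(N)^2\exp\Bigl(c_2\,\frac{\log N\log\log N}{\log g}\Bigr)\Bigr),
$$
with $c_2$ absolute. For large $c$ this is $O(g^{2/3}g^{1/6})$, and so at most
$g/24$.

Fix a nonzero smooth function $w\geq0$ supported in $[1,2]$, with Mellin
transform $\tilde w$, and let $y\in\{x,5x\}$. The explicit formula
\cite[\S5.5]{IK} gives
$$
\sum_{\ell\nmid N}\lambda_{f_i}(\ell^2)\,w(\ell/y)\log\ell
=-\sum_\varrho\tilde w(\varrho)\,y^\varrho+O(\sqrt y\log y+\log N),
$$
where $\varrho$ runs over the nontrivial zeros of $L(s,\Sym^2f_i)$. There are
$O(\log(N(|t|+2)))$ zeros with $|\operatorname{Im}\varrho-t|\leq1$, and
$\tilde w$ decays rapidly. If $i$ is not exceptional, the right side is
therefore
$$
\ll y^{1-\eta}\log N+\frac y{\log N}\ll\frac y{\log N}.
$$
The same holds if we omit the $O(1)$ primes $\ell\in[y,2y]$ for which $\ell+1$
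is a power of $2$. By the prime number theorem, the remaining primes
$\ell\nmid N$ have total weight $\sum w(\ell/y)\log\ell\gg y$.

Thus the weighted mean of $\lambda_{f_i}(\ell^2)$ is at most $1/8$ if $i$ is
not exceptional, and at most $3$ otherwise. The mean of the left side of
(\ref{good}) is at most $g/8+3g/24=g/4$. We obtain odd primes $p\in[x,2x]$ and
$q\in[5x,10x]$ which do not divide $N$ and satisfy (\ref{good}), with $q+1$ not
a power of $2$. They satisfy $q>2p$ and $q^{c_0}\leq g$. Since every simple
factor of $J_0(N)$ over $\Q$ is of real $\GL_2$-type, Theorem \ref{criterion}
applies. $\Box$

\begin{remark}
In Theorem \ref{main}, the integer $N$ must be divisible by the bad primes of
the curve, and not only by those of its Jacobian. The conclusion describes $C$
over $\C$. In the cocompact case we do not determine the algebra $B$, and the
congruence property of $\Gamma$ depends on the conjecture recalled after
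Definition \ref{type}.
\end{remark}

\end{document}
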